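\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Perm}{\operatorname{Perm}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{Defi}{Definition}

\title{A Deterministic FPTAS for the Permanent of Almost Every Regular Bipartite Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $d\ge 3$ we give a deterministic fully polynomial time approximation scheme (FPTAS) for the permanent of almost every $d$-regular bipartite graph. The algorithm counts matchings with $O(\log(n/\epsilon))$ edges and returns an explicit linear combination of these counts, which is within a factor $1\pm\epsilon$ of the permanent. The same counts give the number of matchings of every size. We also obtain an FPTAS for counting perfect matchings in almost every $d$-regular graph. These graphs are constant degree expanders, the class for which Gamarnik and Katz obtained the factor $(1+\epsilon)^n$. Our guarantee does not cover every expander, and the worst case problem remains open.

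The proof expands the matching numbers along the eigenspaces of the Johnson scheme. A positivity argument shows that the terms of the expansion decay geometrically, uniformly in the size of the graph.
\end{abstract}

\section{Introduction}
For an $n$ by $n$ matrix $A=(a_{ij})$, the permanent is the sum of the products $\prod_i a_{i,\sigma(i)}$ over all permutations $\sigma$. If $A$ is the $0,1$ matrix of a bipartite graph $\G$, this sum counts the perfect matchings of $\G$, and we denote it by $\Perm(\G)$. Valiant \cite{Val} proved that computing it exactly is $\#P$-complete.

With randomness the approximation problem is solved. Jerrum and Sinclair \cite{JS} treated graphs in which near-perfect matchings are not too numerous. Jerrum, Sinclair and Vigoda \cite{JSV} gave a fully polynomial randomized scheme for all non-negative matrices, and its running time has since been reduced to $\tilde O(n^3)$ \cite{CGVY}. A randomized scheme for non-bipartite graphs was announced recently \cite{OAI}.

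Deterministic algorithms are much weaker. Linial, Samorodnitsky and Wigderson \cite{LSW} achieved the factor $e^n$, and Anari and Rezaei \cite{AR} the factor $2^{n/2}$. Gamarnik and Katz \cite{GK} reached $(1+\epsilon)^n$ on constant degree expanders, by comparing the permanent with the partition function of all matchings and estimating the latter with the algorithm of \cite{BGKNT}. After improvements of the base $\sqrt2$ in \cite{Ana,NP}, Dong and Jain \cite{DJ} obtained $(1+\epsilon)^n$ for all non-negative matrices. Independently, Kudria, Luo and Majid \cite{KLM} obtained $\exp(o(n))$. For bounded degrees their factor is $\exp(O(n\log\log n/\log n))$. Yi \cite{Yi} gave an FPTAS for classes of dense graphs.

For random regular graphs more is known. Bollob\'as and McKay \cite{BM} computed the first two moments of the number of perfect matchings. The small subgraph conditioning method \cite{RW,Jan95} shows that its fluctuations are explained, in the limit, by the numbers of short cycles. This gives an estimate for each \emph{fixed} accuracy as $n\to\infty$. It does not give an FPTAS, which has to work for every accuracy on the same graph.

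We prove two results. The first is an FPTAS for the permanent of almost every $d$-regular bipartite graph, for every $d\ge3$. It approximates the number of matchings of each size, and hence the partition function at every activity $\lambda$. Its exponent depends on neither $d$ nor $\lambda$, whereas the exponent in \cite{BGKNT} grows like $\sqrt{\lambda d}$. The second is an FPTAS for the number of perfect matchings of almost every $d$-regular graph. Both algorithms depend only on the isomorphism class of the input, so they draw no randomness from its labels. These are average case results. They do not improve the worst case factor of \cite{KLM}, and the algorithms do not certify their output.

As in \cite{GK}, we recover the permanent from partial matchings. The difference is that we do not let the activity grow. We expand the matching numbers in a basis in which the first $m$ terms are determined by matchings with at most $m$ edges, and the remaining terms are exponentially small in $m$. Recovering a partition function from its first few coefficients is the principle of the interpolation method \cite{Bar,PR}, but we use no zero-free region. Orthogonal expansions of subgraph counts were used by Janson \cite{Jan94}, and truncating them is the idea of the low degree method \cite{KWB}. Our bound on the terms is a positivity argument of the kind introduced by Delsarte \cite{Del}. Average case deterministic schemes are also known for the Sherrington--Kirkpatrick model; see the account in \cite{YZ}.

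Section~\ref{sec:prelim} contains the definitions, the results we quote and the main theorems. Bipartite graphs are treated in Section~\ref{sec:bip} and general regular graphs in Section~\ref{sec:gen}. Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries and the main result}\label{sec:prelim}
For a graph $\G$, let $M(k)$ be the number of matchings with $k$ edges, and let
\[
Z(\lambda,\G)=\sum_{k\ge0}M(k)\lambda^k
\]
be the partition function. If $\G$ is an $n$ by $n$ bipartite graph, then $\Perm(\G)=M(n)$. We write $(x)_j=x(x-1)\cdots(x-j+1)$. Throughout, $d\ge3$ is fixed and
\[
N=dn,\qquad \theta=\frac{4(d-1)}{d^2}\le\frac89 .
\]

\begin{Defi}
A deterministic algorithm is an FPTAS for a quantity $Q(\G)$ on a family of graphs if, for every $\G$ in the family and every $\epsilon\in(0,1)$, it returns $\hat Q$ with $|\hat Q-Q(\G)|\le\epsilon Q(\G)$ in time polynomial in the size of $\G$ and $1/\epsilon$.
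\end{Defi}

Let $\Omega$ be a set of $N$ points, divided into $n$ cells of size $d$. A permutation $\pi$ of $\Omega$ defines a $d$-regular bipartite multigraph $\G(\pi)$. Each side has one vertex for each cell, and each $x\in\Omega$ is an edge joining the cell of $x$ on the left to the cell of $\pi(x)$ on the right. This is the configuration model. Every simple $d$-regular bipartite graph arises from the same number of permutations. For uniform $\pi$ and all $n\ge d$, the probability that $\G(\pi)$ is simple is at least a constant $s_d>0$ (see \cite{BM,Wor}).

Let $\mathcal X$ be the family of $n$-element subsets of $\Omega$. For functions on $\mathcal X$ put
\[
\langle f,g\rangle=\binom Nn^{-1}\sum_{X\in\mathcal X}f(X)g(X),\qquad f^\pi(X)=f(\pi X).
\]
We use the standard spectral decomposition of the Johnson scheme \cite{Del,Wil,GM}.

\begin{theorem}\label{thm:johnson}
The space of real functions on $\mathcal X$ is an orthogonal sum $U_0\oplus\dots\oplus U_n$ of pairwise non-isomorphic, absolutely irreducible representations of the symmetric group of $\Omega$. The space $U_0$ consists of the constants, and $\dim U_j=D_j=\binom Nj-\binom N{j-1}$. For $0\le k\le n$, the matrix $B_k(X,X')=\binom{|X\cap X'|}{k}$ acts on $U_j$ as multiplication by
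\[
b_{k,j}=\binom{n-j}{k-j}\binom{N-k-j}{n-k}\quad\text{if }j\le k,\qquad b_{k,j}=0\quad\text{if }j>k.
\]
\end{theorem}

We also need the lower matching theorem of Csikv\'ari \cite{Csi}. Its case $k=n$ is Schrijver's bound \cite{Sch}.

\begin{theorem}\label{thm:lower}
Every $d$-regular $n$ by $n$ bipartite graph satisfies, for $1\le k\le n$,
\[
M(k)\ge\binom nk^2\Big(\frac{dk}{n}\Big)^k\Big(1-\frac kN\Big)^{N-k}.
\]
\end{theorem}

Our first main result is the following.

\begin{theorem}\label{thm:bip}
Fix $d\ge3$. There is a deterministic algorithm which, given a $d$-regular $n$ by $n$ bipartite graph and $\epsilon,\delta\in(0,1)$, returns numbers $\hat M(0),\dots,\hat M(n)$ in time $O((n/\epsilon\delta)^c)$, where $c$ is an absolute constant. For every $n\ge d$ and every $\delta$, all but a fraction $\delta$ of these graphs satisfy
\[
|\hat M(k)-M(k)|\le\epsilon M(k)\qquad\text{for all }\epsilon\in(0,1)\text{ and all }0\le k\le n .
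\]
Moreover, if $\epsilon,\delta\ge n^{-C}$ for a constant $C$, the running time can be taken to be $n^2\epsilon^{-2}\delta^{-1}\log^{O(1)}n$.
\end{theorem}

The exceptional set does not depend on $\epsilon$. Taking $\delta=1/n$, we obtain an FPTAS for $\Perm(\G)$ on a family containing almost every $d$-regular bipartite graph. On the same family, $\sum_k\hat M(k)\lambda^k$ is within a factor $1\pm\epsilon$ of $Z(\lambda,\G)$ for all $\lambda>0$ at once.

The second result removes the assumption that the graph is bipartite.

\begin{theorem}\label{thm:gen}
Fix $d\ge3$. There is a deterministic FPTAS for the number of perfect matchings on a family of graphs which contains a fraction $1-o(1)$ of the $d$-regular graphs on $n$ vertices, as $n\to\infty$ through even values.
\end{theorem}

\section{Constant degree bipartite graphs}\label{sec:bip}
This section proves Theorem~\ref{thm:bip}. We start with an identity that will also be used in Section~\ref{sec:gen}.

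A \emph{density} is a function $\phi\ge0$ on $\mathcal X$ with $\langle\phi,1\rangle=1$. It describes the random set which equals $X$ with probability $\phi(X)/\binom Nn$. We write $\phi_j$ for the projection of $\phi$ onto $U_j$. Put
\[
\beta_{k,j}=\frac{b_{k,j}}{b_{k,0}}=\frac{(k)_j\,(N-n)_j}{(n)_j\,(N-k)_j}.
\]
Then $0\le\beta_{k,j}\le1$, with $\beta_{k,j}>0$ exactly when $j\le k$, and $\beta_{n,j}=1$.

\begin{lemma}\label{lem:expand}
Let $\phi,\psi$ be densities and $\pi$ a permutation of $\Omega$. Let $X$ and $X'$ be random sets with densities $\phi$ and $\psi^\pi$, and define
\[
S_k=\sum_{T\subset\Omega,\ |T|=k}\pr(T\subset X)\,\pr(T\subset X'),\qquad Y_j=\langle\phi_j,\psi_j^\pi\rangle .
\]
Then $Y_0=1$, and for $0\le k\le n$
\begin{equation}\label{eq:expand}
S_k=\frac{\binom nk^2}{\binom Nk}\sum_{j=0}^k\beta_{k,j}Y_j .
\end{equation}
If $\pi$ is uniformly random, then
\begin{equation}\label{eq:schur}
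\E\, Y_iY_j=0\quad(i\ne j),\qquad \E\, Y_j^2=\frac{\|\phi_j\|^2\|\psi_j\|^2}{D_j}.
\end{equation}
\end{lemma}

\begin{proof}
Take $X$ and $X'$ independent. Then $S_k=\E\binom{|X\cap X'|}{k}$, so by Theorem~\ref{thm:johnson}
\[
\binom NnS_k=\langle\phi,B_k\psi^\pi\rangle=\sum_{j=0}^kb_{k,j}Y_j .
\]
This is (\ref{eq:expand}), because $b_{k,0}/\binom Nn=\binom nk^2/\binom Nk$. Since $\phi_0=\psi_0=1$, we have $Y_0=1$. As a function of $\pi$, the quantity $Y_j$ is a matrix coefficient of the representation $U_j$. Hence (\ref{eq:schur}) is a case of Schur's orthogonality relations.
\end{proof}

Call a subset of $\Omega$ a \emph{partial transversal} if it has at most one point in each cell, and a \emph{transversal} if it has exactly one. From now on $\phi$ is the density of a uniformly random transversal $X$. Thus $\pr(T\subset X)=d^{-|T|}$ if $T$ is a partial transversal, and $\pr(T\subset X)=0$ otherwise.

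In this section we take $\psi=\phi$. A set $T$ of edges of $\G(\pi)$ is a matching exactly when both $T$ and $\pi T$ are partial transversals. Therefore $S_k=d^{-2k}M(k)$, and (\ref{eq:expand}) becomes
\begin{equation}\label{eq:Mk}
M(k)=\mu_k\sum_{j=0}^k\beta_{k,j}Y_j,\qquad \mu_k=d^{2k}\binom nk^2\Big/\binom Nk .
\end{equation}
This system is triangular with non-zero diagonal. So $Y_0,\dots,Y_m$ are explicit linear combinations of $M(0),\dots,M(m)$, and in particular they depend only on the graph. Our estimate is the truncated sum
\begin{equation}\label{eq:est}
\hat M_m(k)=\mu_k\sum_{j=0}^m\beta_{k,j}Y_j .
\end{equation}
To control the omitted terms we bound
\[
v_j=\E\,Y_j^2=\frac{\|\phi_j\|^4}{D_j}.
\]

\begin{lemma}\label{lem:var}
There is an absolute constant $C_0$ such that for all $0\le j\le n$
\begin{equation}\label{eq:var}
v_j\le C_0N^{13}\theta^j .
\end{equation}
If $n$ is large enough in terms of $d$, then for $1\le j\le\log^2n$
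\begin{equation}\label{eq:varsmall}
v_j\le3\sqrt j\,(d-1)^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:expand} with $\pi$ the identity. Then $S_k=\binom nkd^{-k}$, and $Y_j=\|\phi_j\|^2\ge0$ for every $j$. All terms on the right side of (\ref{eq:expand}) are non-negative, so each is at most the sum. Hence for every $k$ with $j\le k\le n$
\begin{equation}\label{eq:pos}
\|\phi_j\|^2\le\frac{(N)_k}{d^k(n)_k\,\beta_{k,j}}
=\frac{\binom Nn\binom nk}{d^k\binom{n-j}{k-j}\binom{N-k-j}{n-k}} .
\end{equation}
It remains to choose $k$.

Let $h(t)=t\log t$, with $h(0)=0$. We use the standard estimate
\[
\frac{e^{h(p)-h(r)-h(p-r)}}{p+1}\le\binom pr\le e^{h(p)-h(r)-h(p-r)} .
\]
With $a=j/n$, it turns (\ref{eq:pos}) into $\|\phi_j\|^2\le(N+1)^2\exp(n\Psi(a,k/n))$, where
\begin{align*}
\Psi(a,b)={}&h(d)-h(d-1)+h(d-1-a)-h(1-a)\\
&-h(d-a-b)+h(1-b)+h(b-a)-h(b)-b\log d .
\end{align*}
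Set
\[
b(a)=\sqrt{\frac{a(d-a)}{d-1}},\qquad k=\lceil n\,b(a)\rceil .
\]
Since $a\le b(a)\le1$, we have $j\le k\le n$. If $t,t'\in[0,d]$ and $|t-t'|\le1/n$, then integrating $|h'|\le1+|\log t|$ gives $n|h(t)-h(t')|\le2+\log N$. Four of the terms $h(\cdot)$ in $\Psi$ depend on $b$, and $-b\log d$ decreases in $b$. Therefore
\[
\|\phi_j\|^2\le e^8(N+1)^6\exp\big(n\Psi(a,b(a))\big).
\]
Also $D_j=\binom Nj\frac{N-2j+1}{N-j+1}\ge\frac12\binom Nj$, because $j\le N/3$. We obtain
\begin{equation}\label{eq:Phi}
v_j\le2e^{16}(N+1)^{13}e^{n\Phi(a)},\qquad
\Phi(a)=2\Psi(a,b(a))-h(d)+h(a)+h(d-a).
\end{equation}

The function $\Phi$ is continuous on $[0,1]$ and $\Phi(0)=0$. For $0<a<1$ we have $a<b(a)<1$ and
\[
\frac{\partial\Psi}{\partial b}=\log\frac{(d-a-b)(b-a)}{d\,b\,(1-b)},\qquad
\frac{\partial\Psi}{\partial a}=\log\frac{(d-a-b)(1-a)}{(d-1-a)(b-a)} .
\]
The first derivative vanishes when $(d-1)b^2=a(d-a)$, that is, at $b=b(a)$. To evaluate the second, put $x=\sqrt{d-a}$, $y=\sqrt a$ and $s=\sqrt{d-1}$. Then $b(a)=xy/s$, and at this point
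\begin{align*}
d-a-b&=x(sx-y)/s, & d(1-a)&=x^2-s^2y^2,\\
b-a&=y(x-sy)/s, & d(d-1-a)&=s^2x^2-y^2 .
\end{align*}
Hence $\partial\Psi/\partial a=\log\frac{x(x+sy)}{y(sx+y)}$. The derivative of $h(a)+h(d-a)$ is $2\log(y/x)$, so
\[
\Phi'(a)=2\log\frac{x+sy}{sx+y}.
\]
Because $s>1$, the last fraction increases with $y/x$. Moreover $y/x\le1/s$, and at $y/x=1/s$ the fraction equals $2s/d$. Thus $\Phi'(a)\le\log\theta$, and so $n\Phi(a)\le j\log\theta$. Together with (\ref{eq:Phi}) this proves (\ref{eq:var}).

For (\ref{eq:varsmall}) put $q=1-1/d$ and $k=\lceil\sqrt{jn/q}\,\rceil$. Then $\sqrt n\le k=O(\sqrt n\log n)$. Uniformly in $1\le j\le\log^2n$,
\[
\frac{(N)_k}{d^k(n)_k}=\prod_{i<k}\frac{1-i/N}{1-i/n}
=\exp\Big(\frac{qk^2}{2n}+o(1)\Big)=e^{j/2+o(1)},
\qquad
\frac1{\beta_{k,j}}=(1+o(1))\Big(\frac n{qk}\Big)^j .
\]
By (\ref{eq:pos}), $\|\phi_j\|^4\le(1+o(1))(en/qj)^j$. Finally $D_j=(1+o(1))N^j/j!$, while $j!\le e\sqrt j\,(j/e)^j$ and $qd=d-1$. This gives $v_j\le(e+o(1))\sqrt j\,(d-1)^{-j}$.
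\end{proof}

Next we compute the first matching numbers. We run the recursion of \cite{BGKNT} on formal power series; see \cite{PR} for a more general method.

\begin{lemma}\label{lem:compute}
For a graph with at most $2n$ vertices and degrees at most $d$, the numbers $M(0),\dots,M(m)$ can be computed exactly in time $n(d-1)^m(m+\log n)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $p(\G,v)=Z(\lambda,\G-v)/Z(\lambda,\G)$, a power series in $\lambda$ with integer coefficients. Splitting the matchings according to the partner of $v$ gives
\[
\frac1{p(\G,v)}=1+\lambda\sum_{u\sim v}p(\G-v,u).
\]
To find $p(\G,v)$ modulo $\lambda^{m+1}$ we need the series on the right only modulo $\lambda^m$, and modulo $\lambda$ they all equal $1$. So the recursion has depth $m$. It branches at most $d$ ways at the root and at most $d-1$ ways elsewhere, and hence has $O((d-1)^m)$ nodes. By induction, the coefficients of each series are dominated in absolute value by those of the solution of $P=1/(1-d\lambda P)$. The coefficient of $\lambda^r$ is therefore at most $(4d)^r$ in absolute value.

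Now insert the vertices of $\G$ one at a time, multiplying by the corresponding series $1/p$ at each step. This yields $Z(\lambda,\G)$ modulo $\lambda^{m+1}$. Every partial product is the partition function of a subgraph, so the coefficients we keep have $O(m\log N)$ bits.
\end{proof}

\begin{coro}\label{cor:error}
Let $n\ge d$ and $\delta\in(0,1)$. All but a fraction $\delta$ of the $d$-regular $n$ by $n$ bipartite graphs satisfy, for all $0\le m,k\le n$,
\begin{equation}\label{eq:error}
\frac{|\hat M_m(k)-M(k)|}{M(k)}\le4\sqrt{\frac n{s_d\delta}}\ \sum_{j=m+1}^n(j+1)\sqrt{v_j}.
\end{equation}
\end{coro}

\begin{proof}
Let $K=\sqrt{2/(s_d\delta)}$. By Markov's inequality for $Y_j^2$ and a union bound, the inequalities
\begin{equation}\label{eq:good}
|Y_j|\le K(j+1)\sqrt{v_j},\qquad 0\le j\le n,
\end{equation}
all hold except with probability at most $K^{-2}\sum_{j\ge0}(j+1)^{-2}\le s_d\delta$. Conditioning on $\G(\pi)$ being simple, we see that they hold for all but a fraction $\delta$ of the simple graphs.

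For $1\le k\le n$ we have the standard bound $\binom Nk\ge(8k)^{-1/2}(N/k)^k(1-k/N)^{-(N-k)}$. With Theorem~\ref{thm:lower} it gives $\mu_k\le\sqrt{8n}\,M(k)$, which is also true for $k=0$. Since $0\le\beta_{k,j}\le1$, equations (\ref{eq:Mk}) and (\ref{eq:est}) give
\[
|\hat M_m(k)-M(k)|\le\mu_k\sum_{j>m}|Y_j|\le\sqrt{8n}\,M(k)\sum_{j>m}|Y_j| .
\]
Substituting (\ref{eq:good}) proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
For a value of $m$ specified below, the algorithm computes $M(0),\dots,M(m)$ by Lemma~\ref{lem:compute}. It then solves the first $m+1$ equations of (\ref{eq:Mk}) for $Y_0,\dots,Y_m$ in exact rational arithmetic, and returns the numbers $\hat M_m(k)$. The linear system has entries of $O(m\log N)$ bits. The numerators and denominators of $\mu_0,\dots,\mu_n$ have $O(n)$ bits, and each is obtained from the preceding one by multiplications and divisions by small integers. The total time is therefore
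\begin{equation}\label{eq:time}
\big(n(d-1)^m+n^2\big)(m+\log n)^{O(1)} .
\end{equation}
The set of graphs in Corollary~\ref{cor:error} does not depend on $m$. It suffices to choose $m$ so that the right side of (\ref{eq:error}) is at most $\epsilon$.

By (\ref{eq:var}) and $\theta\le8/9$, that right side is at most $C_1\delta^{-1/2}N^8\theta^{m/2}$ for a constant $C_1=C_1(d)\ge1$. Let $m$ be the least integer for which this is at most $\epsilon$. If that integer exceeds $n$, take $m=n$, in which case the output is exact. We have $d-1\le\theta^{-6}$ for all $d\ge3$. This is checked directly for $d\le5$, and follows from $\theta^{-1}\ge d/4$ for $d\ge6$. Hence
\[
(d-1)^m\le d\,\theta^{-6(m-1)}\le d\big(C_1\delta^{-1/2}N^8/\epsilon\big)^{12},
\]
and (\ref{eq:time}) is $O((n/\epsilon\delta)^c)$ for an absolute constant $c$.

Now suppose $\epsilon,\delta\ge n^{-C}$. Let $m$ be the least integer with $(d-1)^m\ge n\epsilon^{-2}\delta^{-1}\log^3n$, so that $m=O(\log n)$. By (\ref{eq:var}), the terms with $j>\log^2n$ contribute $n^{-\omega(1)}$ to (\ref{eq:error}). By (\ref{eq:varsmall}), the other terms contribute
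\[
O\big(\sqrt{n/\delta}\;m^{5/4}(d-1)^{-m/2}\big)=O(\epsilon\log^{-1/4}n).
\]
The total is at most $\epsilon$ once $n$ exceeds a constant depending on $d$ and $C$. For smaller $n$ we take $m=n$. With this choice (\ref{eq:time}) is $n^2\epsilon^{-2}\delta^{-1}\log^{O(1)}n$.
\end{proof}

\section{General graphs}\label{sec:gen}
\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $n$ be even. We keep $\Omega$, its cells and the density $\phi$, and we fix a partition of $\Omega$ into $N/2$ pairs. A permutation $\pi$ defines a $d$-regular multigraph whose vertices are the $n$ cells and whose edges are the preimages of the pairs under $\pi$. For uniform $\pi$ this is the configuration model. Conditioned on being simple it is a uniformly random $d$-regular graph, and the probability of being simple has a positive limit \cite{Wor}.

Let $\mathcal Y\subset\mathcal X$ be the family of unions of $n/2$ pairs, and let $\psi$ be the density of a uniform member of $\mathcal Y$. Then $\psi^\pi$ is the density of the union of $n/2$ randomly chosen edges. Define $S_k$ and $Y_j$ as in Lemma~\ref{lem:expand} for these $\phi$ and $\psi$. Perfect matchings correspond to transversals which are unions of edges. So $S_n=M(n/2)/(d^n|\mathcal Y|)$, and (\ref{eq:expand}) gives
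\begin{equation}\label{eq:haf}
M(n/2)=\mu\sum_{j=0}^nY_j,\qquad \mu=d^n\binom{N/2}{n/2}\Big/\binom Nn .
\end{equation}
By (\ref{eq:schur}) and $Y_0=1$, the number $\mu$ is the mean of $M(n/2)$. We will again truncate the sum.

We first show that $Y_0,\dots,Y_m$ can be computed from $M(0),\dots,M(\lfloor m/2\rfloor)$. Fix $k\le m$, and let $t_i$ be the number of partial transversals of size $k$ which contain exactly $i$ edges. Such a set meets exactly $k-i$ edges, so
\[
S_k=d^{-k}\sum_{i\le k/2}t_i\,\frac{(n/2)_{k-i}}{(N/2)_{k-i}} .
\]
Counting partial transversals of size $k$ together with $l$ of the edges they contain gives
\[
\sum_{i\ge l}\binom il t_i=M(l)\binom{n-2l}{k-2l}d^{\,k-2l},\qquad 0\le l\le k/2 .
\]
This triangular system determines the $t_i$, and hence $S_k$. The triangular system (\ref{eq:expand}) then determines $Y_0,\dots,Y_m$.

Next we bound $\E\,Y_j^2$. Let $R$ be the number of $X\in\mathcal Y$ with $\pi X\in\mathcal Y$. By Vandermonde's identity and the log-concavity of binomial coefficients, $\binom Nn\le(n+1)\binom{N/2}{n/2}^2$. Hence
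\[
\langle\psi,\psi^\pi\rangle=\binom Nn\frac{R}{|\mathcal Y|^2}\le(n+1)R .
\]
For $0\le r\le n/2$, let $A_r$ and $A_r'$ be the numbers of ordered pairs of sets with intersection of size $2r$, taken from $\mathcal Y$ and from $\mathcal X$ respectively:
\[
A_r=\binom{N/2}{r,\ \frac n2-r,\ \frac n2-r,\ \frac N2-n+r},\qquad
A_r'=\binom{N}{2r,\ n-2r,\ n-2r,\ N-2n+2r}.
\]
A uniform $\pi$ sends a given such pair to each of the $A_r'$ pairs with equal probability, so $\E R^2=\sum_rA_r^2/A_r'$. The number $A_r'$ counts the colorings of $N$ points with four color classes of prescribed sizes. The number $A_r^2$ counts those in which a fixed set of $N/2$ points contains half of each class. Thus $A_r^2\le A_r'$ and $\E R^2\le n+1$. Applying (\ref{eq:schur}) to the pair $\psi,\psi$, we obtain
\[
\sum_j\frac{\|\psi_j\|^4}{D_j}=\E\,\langle\psi,\psi^\pi\rangle^2\le(n+1)^3 .
\]
Applying (\ref{eq:schur}) to the pair $\phi,\psi$ and using (\ref{eq:var}),
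\[
\E\,Y_j^2=\frac{\|\phi_j\|^2}{\sqrt{D_j}}\cdot\frac{\|\psi_j\|^2}{\sqrt{D_j}}
\le\sqrt{v_j}\,(n+1)^{3/2}=O(N^8\theta^{j/2}).
\]
By Markov's inequality and a union bound over $j$, with probability $1-O(1/n)$ we have
\begin{equation}\label{eq:good2}
|Y_j|\le N^5\theta^{j/4}\qquad\text{for all }0\le j\le n .
\end{equation}

Theorem~\ref{thm:lower} is not available here. In its place we use a theorem of Janson \cite{Jan95}: in the configuration model with $d\ge3$ and $n$ even, $M(n/2)/\mu$ converges in distribution to an almost surely positive random variable. In particular $M(n/2)\ge\mu/n$ with probability $1-o(1)$. The probability of being simple is bounded below, so this inequality and (\ref{eq:good2}) both hold for a fraction $1-o(1)$ of the simple $d$-regular graphs. These graphs form our family, which does not depend on $\epsilon$.

For a graph in the family and every $m\le n$, equation (\ref{eq:haf}) gives
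\[
\Big|\mu\sum_{j=0}^mY_j-M(n/2)\Big|\le\mu N^5\sum_{j>m}\theta^{j/4}\le C_2N^6\theta^{m/4}M(n/2),
\]
where $C_2\ge1$ is an absolute constant. Let $m$ be the least integer with $C_2N^6\theta^{m/4}\le\epsilon$, or $n$ if that is smaller, and return $\mu\sum_{j\le m}Y_j$. Since $d-1\le\theta^{-6}$, we have $(d-1)^{m/2}\le d\,(C_2N^6/\epsilon)^{12}$. By Lemma~\ref{lem:compute}, the required matching numbers, and hence the output, are computed in time polynomial in $n$ and $1/\epsilon$.
\end{proof}

\section{Conclusions}\label{sec:concl}
For almost every regular graph, the number of perfect matchings is determined within a factor $1\pm\epsilon$ by the numbers of matchings with $O(\log(n/\epsilon))$ edges. This gives a deterministic FPTAS for every degree $d\ge3$.

The main question left open is the worst case. The expansion (\ref{eq:Mk}) is exact for every regular bipartite graph, and the randomness of the graph is used only to obtain (\ref{eq:good}). Any class of graphs on which $|Y_j|\le n^{O(1)}\rho^j$ for a fixed $\rho<1$ therefore admits an FPTAS. It would be interesting to derive such a bound from a checkable condition, such as a spectral gap together with large girth.

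A second direction is to leave the regular case. The proof of Lemma~\ref{lem:var} uses only the inequality $\sum_{|T|=k}\pr(T\subset X)^2\le\binom nkd^{-k}$. This holds for every random $n$-element set with $\pr(T\subset X)\le d^{-|T|}$ for all $T$, and in particular for every negatively associated one with equal marginals. For irregular or weighted graphs the marginals are not equal, and one would presumably have to expand the logarithm of the permanent instead.

\end{document}
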